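\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage[colorlinks=true,citecolor=magenta,linkcolor=magenta]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fe}{\mathfrak e}
\newcommand{\vv}{\mathbf v}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
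\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Energy conservation away from shocks]{Energy conservation away from shocks for the one-dimensional compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known criteria for energy conservation in the compressible Euler equations assume fractional differentiability, typically of order $1/3$. We show that in one space dimension none has to be assumed for solutions that satisfy the local energy inequality. Every continuous solution of this kind conserves energy, whatever its modulus of continuity and its vacuum set. Away from vacuum we also allow jumps. If, for each $\delta>0$, the number of oscillations of size $\delta$ is integrable in time, then the solution automatically has Onsager-critical Besov regularity, and its dissipation is exactly the sum of the Rankine--Hugoniot contributions of its shocks. The same holds for genuinely nonlinear $2\times2$ systems under a single entropy inequality. For these systems we deduce that continuous entropy solutions are locally Lipschitz and unique.
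\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

Let $\Omega$ be the circle $\T$ or an open interval, and let $Q_T=(0,T)\times\Omega$. We consider the \textit{one-dimensional compressible Euler equation}
\begin{equation}\label{Ec}\tag{Ec}
\begin{cases}
\pa_t\vr+\pa_x(\vr u)=0,&\text{ in }Q_T,\\
\pa_t(\vr u)+\pa_x(\vr u^2+p(\vr))=0,&\text{ in }Q_T,
\end{cases}
\end{equation}
for a density $\vr\ge0$ and a velocity $u$. The pressure law satisfies
\begin{equation}\label{pressure}
p\in C^1([0,\infty))\cap C^\infty((0,\infty)),\qquad p(0)=0,\qquad p'>0\ \text{ and }\ 2p'+\vr p''>0\ \text{ for }\vr>0 .
\end{equation}
This covers $p(\vr)=\vr^\gamma$ for every $\gamma\ge1$. The energy density, the energy flux and the energy defect are
\[
\cE=\frac12\vr u^2+\vr\int_1^\vr\frac{p(s)}{s^2}ds,\qquad \cF=(\cE+p(\vr))u,\qquad \cD=-\pa_t\cE-\pa_x\cF .
\]
The usual admissibility condition is the local energy inequality $\cD\ge0$. It makes $\cD$ a Radon measure. We ask where this measure can live.

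\medskip
For incompressible flows, Onsager \cite{Ons49} predicted that the H\"older exponent $1/3$ separates conservation from dissipation of energy. The two halves of the prediction were proved in \cite{CET94} and \cite{Ise18}. For compressible flows, conservation under Besov conditions of the same type is due to Feireisl, Gwiazda, \'Swierczewska-Gwiazda and Wiedemann \cite{FGGW17}. Vacuum was studied by Akramov, D\k{e}biec, Skipper and Wiedemann \cite{ADSW} and by Nguyen, Nguyen and Tang \cite{NNT}. The criterion of \cite{NNT} asks for a third of a derivative on both unknowns, for a Lipschitz density near vacuum, and for a vacuum set of measure zero. In three dimensions some differentiability is necessary. Giri and Kwon \cite{GK22} constructed H\"older continuous solutions with $\cD\ge0$ and $\cD\neq0$, and Mao and Qu \cite{MQ26} constructed nonconservative solutions with any exponent below $1/3$.

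In one dimension the classical picture is that a gas loses energy at shocks and nowhere else. This is a theorem for solutions of bounded variation; see \cite{Daf16}, \cite[Theorem 4.3]{FGGW17} and the recent work of Inversi \cite{Inv26}. For scalar laws much more is known. Continuous solutions do not dissipate (Dafermos \cite{Daf06}), and for a convex flux one entropy inequality implies all the others \cite{Pan94,DOW04}. For $2\times2$ systems, the kinetic theory of Ancona, Marconi and Talamini \cite{AMT25,Tal26} goes below bounded variation, but it starts from bounds on the production of a whole family of entropies. With one entropy there are uniqueness theorems for data of small variation \cite{CKV22}, and there are also convex integration constructions \cite{Kru26}. Without any entropy condition, Chen, Vasseur and Yu \cite{CVY24} found a genuinely nonlinear $2\times2$ system whose continuous solutions are not unique, and asked whether a convex entropy restores uniqueness. Obstructions to their construction at higher regularity are given in \cite{CFK26}.

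\medskip
We prove the classical picture from the energy inequality and a qualitative hypothesis, which involves neither a modulus of continuity nor a bound on the variation.

\begin{definition}
A weak solution of \eqref{Ec} is a bounded pair $(\vr,u)$ with $\vr\ge0$ which satisfies \eqref{Ec} in the sense of distributions.
\end{definition}

\begin{definition}\label{tame}
A bounded measurable function $U$ on $Q_T$ is called \emph{tame} if, for every rectangle $J\times I\Subset Q_T$ and every $\delta>0$, there is $N_\delta\in L^1(J)$ with the following property. For a.e. $t\in J$, the interval $I$ can be cut into at most $N_\delta(t)$ intervals on each of which the essential oscillation of $U(t,\cdot)$ is at most $\delta$.
\end{definition}

Nothing is required of $N_\delta$ as $\delta\to0$. Every bounded continuous function is tame. So is every bounded function in $L^1_tBV_x$, and tameness is preserved by sums, products and uniform limits. For a.e. $t$, a tame function has one-sided essential limits $U^\pm(t,x)$ at every $x$. We write $[U]=U^+-U^-$, and sums over $x$ run over the countably many jumps of $U(t,\cdot)$.

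\begin{theorem}[Energy balance for \eqref{Ec} with shocks]\label{shocks}
Assume \eqref{pressure}. Let $(\vr,u)$ be a tame weak solution of \eqref{Ec} with $\vr\ge\underline\vr>0$, and suppose that $\cD$ is a Radon measure.
\begin{itemize}
\item[(i)] For every rectangle $\cB\Subset Q_T$,
\[
\iint_{\cB}|(\vr,u)(t,x+y)-(\vr,u)(t,x)|^3dxdt=O(|y|)\quad\text{ as }y\to0 .
\]
\item[(ii)] For a.e. $t$, every jump satisfies the Rankine--Hugoniot conditions with some speed $\sigma$, and
\[
\langle\cD,\varphi\rangle=\int_0^T\sum_x\big(\sigma[\cE]-[\cF]\big)\varphi(t,x)\,dt\qquad\forall\varphi\in C_c^\infty(Q_T).
\]
\item[(iii)] If $\cD\ge0$, then the entropy inequality holds for every smooth entropy that is convex in $(\vr,\vr u)$ on $\{\vr>0\}$.
\end{itemize}
\end{theorem}

Onsager's exponent thus appears as a conclusion. A single shock shows that it is optimal in (i). For continuous solutions we can also admit vacuum.

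\begin{theorem}[Conservation of energy for continuous solutions of \eqref{Ec}]\label{vacuum}
Assume \eqref{pressure}. Let $(\vr,u)$ be a weak solution of \eqref{Ec} such that $\vr$ is continuous in $Q_T$ and $u$ is continuous in $\{\vr>0\}$. Suppose that $\cD$ is a Radon measure on the open set $\{\vr>0\}$. Then $(\vr,u)$ is locally Lipschitz in $\{\vr>0\}$, and
\[
\pa_t\cE+\pa_x\cF=0\quad\text{ in all of }Q_T .
\]
In particular $\int_\Omega\cE(t,x)dx$ is constant on $(0,T)$ if $\Omega=\T$, or if $\Omega$ is bounded and $\vr u(t,\cdot)$ tends to $0$ at $\pa\Omega$ for each $t$.
\end{theorem}

Both results come from a theorem on systems of two balance laws
\begin{equation}\label{S}\tag{S}
\pa_tU+\pa_xf(U)=g,\qquad g\in L^\infty(Q_T;\R^2),
\end{equation}
where $f$ is smooth on a convex open set $\cU\subset\R^2$. We assume the following.
\begin{itemize}
\item[(H1)] $Df$ has distinct real eigenvalues $\lambda_1,\lambda_2$. There are smooth Riemann invariants $w,z$, with $\na w\,Df=\lambda_1\na w$ and $\na z\,Df=\lambda_2\na z$, which map $\cU$ diffeomorphically onto a convex set.
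\item[(H2)] Both fields are genuinely nonlinear: $\pa_w\lambda_1>0$ and $\pa_z\lambda_2>0$.
\item[(H3)] There is a smooth entropy pair $(\eta,q)$, that is $\na q=\na\eta\,Df$, with $D^2\eta>0$.
\end{itemize}
Every strictly hyperbolic, genuinely nonlinear $2\times2$ system satisfies (H1)--(H3) on small balls. The dissipation of an entropy pair $(\tilde\eta,\tilde q)$ is the distribution
\[
\mu_{\tilde\eta}=\na\tilde\eta(U)g-\pa_t\tilde\eta(U)-\pa_x\tilde q(U).
\]

\begin{theorem}[Entropy balance for \eqref{S}]\label{general}
Assume {\rm(H1)--(H3)}. Let $U$ be a tame weak solution of \eqref{S} with values in a compact convex set $K\subset\cU$. Suppose that $\mu_\eta$ is a Radon measure for the single entropy $\eta$ in {\rm(H3)}. Then, for every rectangle $\cB\Subset Q_T$,
\begin{equation}\label{besov}
\iint_{\cB}|U(t,x+y)-U(t,x)|^3dxdt=O(|y|)\quad\text{ as }y\to0 .
\end{equation}
For a.e. $t$, every jump satisfies $[f(U)]=\sigma[U]$ for some $\sigma$. For every smooth entropy pair defined near $K$, the dissipation $\mu_{\tilde\eta}$ is a Radon measure and
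\begin{equation}\label{formula}
\langle\mu_{\tilde\eta},\varphi\rangle=\int_0^T\sum_x\big(\sigma[\tilde\eta(U)]-[\tilde q(U)]\big)\varphi(t,x)\,dt\qquad\forall\varphi\in C_c^\infty(Q_T).
\end{equation}
\end{theorem}

\begin{theorem}[Continuous solutions of \eqref{S}]\label{continuous}
Assume {\rm(H1)--(H3)} and $g=0$. A continuous weak solution $U:Q_T\to\cU$ for which $\mu_\eta$ is a Radon measure is locally Lipschitz. If $\Omega=\T$, two such solutions in $C([0,T)\times\T;\cU)$ with the same initial value coincide.
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item Theorem \ref{continuous} answers the question of \cite{CVY24} for genuinely nonlinear systems. The example of that paper shows that the assumption on $\mu_\eta$ cannot be dropped from it.
\item A radially symmetric solution of the Euler equations in $\R^d$, $d\ge2$, solves \eqref{S} in the variable $r=|x|>0$, with $g=-\frac{d-1}{r}(\vr u,\vr u^2)$. Cutting out the set $\{r<\eps\}$ costs $O(\eps^{d-1})$ in the energy balance. Hence continuous radial solutions with positive density and $\cD\ge0$ satisfy $\cD=0$. By \cite{GK22}, this is false without the symmetry.
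\item We make no claim about bounded solutions that are not tame, nor about shocks in the presence of vacuum.
\end{itemize}
\end{remark}

The proof starts from two classical ideas. Lax \cite{Lax64} observed that, for smooth solutions, a multiple of $\pa_xw$ obeys a Riccati equation along characteristics. Dafermos \cite{Daf06} treated continuous scalar solutions by averaging over one side of a characteristic. We build from one-sided averages a substitute for $\eps\pa_xw$ that obeys a Riccati inequality at each scale $\eps$. For a system, waves of the other family add two quadratic terms with no sign. The entropy $\eta$ removes one of them. An interaction functional, in the spirit of the div-curl estimates of \cite{GP13}, removes the other.

The resulting inequality holds only along characteristics, which may cluster, so it cannot simply be integrated in $x$. We first maximize the functional over all probability measures within a small quadratic Wasserstein distance of $\delta_x$. Such maxima are familiar in robust optimization \cite{BDOW21}. The maximum satisfies an inequality with a smooth drift, and this one can be integrated.

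\medskip
\textbf{Organization of the paper}: Theorems \ref{general} and \ref{continuous} are proved in Sections \ref{sec:general} and \ref{sec:continuous}. Sections \ref{sec:shocks} and \ref{sec:vacuum} derive Theorems \ref{shocks} and \ref{vacuum}. Appendix \ref{appendix} contains three elementary lemmas.

\medskip
{\bf Notation:}
\begin{itemize}
\item $C$ and $c$ are positive constants that depend only on the system, on $\eta$ and on $K$. Constants $C_*$ may also depend on the solution, on cut-off functions and on the parameters $L,\nu,\delta$ below. They never depend on $\eps$ or on the smoothing scales.
\item $\|\cdot\|_k$ is the $L^k$ norm in $(t,x)$. We write $w,z,\lambda_i$ also for their compositions with $U$.
\item For a function $\phi$ of $x\in\R$ and $\eps>0$ we set
\begin{gather*}
S_\eps\phi(x)=\frac12\int_\R e^{-|h|}\phi(x+\eps h)dh,\qquad
\Delta_\eps\phi(x)=2\eps\pa_xS_\eps\phi(x)=\int_\R\mathrm{sgn}(h)e^{-|h|}\phi(x+\eps h)dh,\\
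G[\phi](x)=\int_{-4}^4|\phi(x+\eps h)-\phi(x)|^2dh,\qquad
\cQ[\phi](x)=\int_\R e^{-|h|/2}|\phi(x+\eps h)-\phi(x)|^2dh,\\
\cV[\phi](x)=\iint_{\R^2}e^{-(|h|+|h'|)/2}|\phi(x+\eps h)-\phi(x+\eps h')|^2dhdh'.
\end{gather*}
Unlike $G$ and $\cQ$, the variance $\cV$ does not involve the point value $\phi(x)$.
\item Given $r>0$ and $\phi\ge0$, we put $\phi^\sharp(x)=\sup_{y\in\R}\phi(x+y)/(1+y^2/r^2)$.
\end{itemize}

\section{Proof of Theorem \ref{general}}\label{sec:general}

The statement is local. We fix an open rectangle $\cB=J\times I\Subset Q_T$ and regard $I$ as an interval of $\R$. For Borel sets $A\subset\cB$, define
\[
\cJ(A)=\int_J\ \sum_{x:\,(t,x)\in A}|[U](t,x)|^3\,dt .
\]
The main task is to show that $|\mu_\eta|\le C\cJ$.

\subsection{The jumps}

\begin{lemma}\label{jumps}
Up to a null set of times, the jump points in $\cB$ form a countable disjoint union of sets $\{(t,\gamma(t)):t\in E\}$ with $E$ compact and $\gamma$ Lipschitz. On each of them $[f(U)]=\gamma'[U]$ for a.e. $t$. If $\mu_{\tilde\eta}$ is a measure, its restriction to such a set is $(\gamma'[\tilde\eta]-[\tilde q])dt$. Moreover $\cJ(\cB)<\infty$.
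\end{lemma}

\begin{proof}
Discard a null set of times, so that $U^\pm(t,\cdot)$ exist and $U(t,\cdot)$ agrees with the weakly continuous representative of the solution. The functions $U^\pm$ are Borel, being limits of one-sided averages. The jump set has countable time slices, so by the Lusin--Novikov theorem it is a countable disjoint union of Borel graphs. By the theorems of Lusin and Egorov we may take each graph $\gamma$ over a compact set $E$ on which $\gamma$ and $U^\pm(t,\gamma(t))$ are continuous and the one-sided limits are attained uniformly.

Let $t,t'\in E$ be close, with $r=|\gamma(t)-\gamma(t')|>0$. Average $U$ against a smooth even kernel of width $r$ centered at $\gamma(t)$. At time $t$ the average is close to $(U^++U^-)/2$, and at time $t'$ it is close to $U^+$ or to $U^-$. By \eqref{S} the two averages differ by at most $C_*|t-t'|/r$. Since $|[U]|$ is bounded below on $E$, the function $\gamma$ is Lipschitz on $E$. Extend it to a Lipschitz map $J\to I$.

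Test $\mu_{\tilde\eta}$ with $\varphi(t)\chi((x-\gamma(t))/r)$, where $\chi\in C_c^\infty(\R)$ and $\chi(0)=1$, and let $r\to0$. The restriction of $\mu_{\tilde\eta}$ to the graph of $\gamma$ is $d(t)dt$, where $d$ is the weak-$*$ limit of the uniformly bounded functions
\[
\frac1r\int\chi'(y/r)\,(\tilde q-\gamma'(t)\tilde\eta)\big(U(t,\gamma(t)+y)\big)dy .
\]
These converge to $\gamma'[\tilde\eta]-[\tilde q]$ a.e. on $E$. Taking the components of $U$ as entropies gives $[f(U)]=\gamma'[U]$.

By Lemma \ref{lax}, the jumps of size at most $\delta_1$ contribute at most $C|\mu_\eta|(\cB)$ to $\cJ(\cB)$. At time $t$ there are at most $N_{\delta_1}(t)$ larger jumps. Hence $\cJ(\cB)<\infty$.
\end{proof}

\subsection{A Riccati inequality at scale $\eps$}

Let $\omega$ be a product mollifier, of scale $\tau$ in time and $\ell$ in space. Let $\chi(x)\in[0,1]$ be a smooth cut-off function equal to $1$ on $I$ and supported in a slightly larger interval, and fix $U_0\in K$. For a function $\Psi$ of the state, put
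\[
\{\Psi\}=\chi\,(\Psi(U)\star\omega)+(1-\chi)\Psi(U_0).
\]
Until Section \ref{sec:error} we write $U$ for $\{\mathrm{id}\}$, which is smooth on $\overline J\times\R$ and takes values in $K$. With $R_1=\{f\}-f(U)$, $R_2=\{\eta\}-\eta(U)$, $R_3=\{q\}-q(U)$ and $\mu=\chi\,(\mu_\eta\star\omega)$, we have
\begin{equation}\label{approx}
\pa_tU+\pa_x(f(U)+R_1)=g_1,\qquad \pa_t(\eta(U)+R_2)+\pa_x(q(U)+R_3)=g_2-\mu ,
\end{equation}
where $|g_1|+|g_2|\le C_*$ and $\|\mu\|_1\le C_*$. We will let $\tau\to0$, then $\ell\to0$, and finally $\eps\to0$.

Given $\delta\in(0,1)$, set $b=|R_1|+|R_2|+|R_3|+\eps(\|g_1\|_\infty+\|g_2\|_\infty)$ and
\[
\fe(x)=b(x)+\int_\R e^{-|h|/2}\Big(b(x+\eps h)+\big(|U(x+\eps h)-U(x)|-\delta\big)_+\Big)dh .
\]
Throughout, $\eps$ is so small that $\fe\le C$. Write $\cQ=\cQ[U]$, $\cV=\cV[U]$ and
\[
\cC(x)=\int_\R e^{-|h|/2}|U(x+\eps h)-U(x)|^3dh .
\]
Then
\begin{equation}\label{cubic}
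\cQ^{3/2}\le C\cC,\qquad \cC\le\delta\cQ+C\fe,\qquad \cQ\le C(\delta^2+\fe).
\end{equation}

\begin{proposition}\label{riccati}
There is $c_0>0$ such that, for $0<\nu\le1$ and $\delta\le c_0\nu$, there is a smooth function $H$ on $\overline J\times\R$ with
\begin{gather}
\eps(\pa_t+\lambda_1\pa_x)H+c\big(H^2+G[w]+\nu\cQ\big)\le C\big(\nu\cV+\fe+\eps S_\eps|\mu|\big),\label{ric}\\
|H|+\eps|\pa_xH|\le C(\cQ+\fe)^{1/2}.\label{size}
\end{gather}
Moreover, with $\mathfrak r=(\delta\cQ+\fe)^{1/2}$,
\begin{equation}\label{compare}
|H|\le C(1+S_\eps)\big(|\Delta_\eps w|+\mathfrak r\big),\qquad |\Delta_\eps w|\le C(1+S_\eps)\big(|H|+\mathfrak r\big).
\end{equation}
The same holds with $(z,\lambda_2)$ in place of $(w,\lambda_1)$.
\end{proposition}

The hypotheses are symmetric in the two families, so we treat $w$ only. Let $r_1=\pa_wU$ and $r_2=\pa_zU$ be the right eigenvectors. Define the following functions of the state:
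\[
\kappa_1=\tfrac12\na w\,D^2f(r_2,r_2),\quad
\kappa_2=\tfrac12(\lambda_2-\lambda_1)D^2\eta(r_2,r_2),\quad
\alpha=-\frac{\kappa_1+\nu}{\kappa_2},\quad
\beta=\frac{\pa_z\lambda_1}{\lambda_1-\lambda_2}.
\]
Note that $\kappa_2\ne0$. By (H1) there is a smooth $\Theta>0$ with
\begin{equation}\label{Theta}
\pa_z\log\Theta=\beta,\qquad c\le\Theta\le1\ \text{ on }K.
\end{equation}
This is the integrating factor of \cite{Lax64}.

Take a reference state $V\in K$ and a sign, and put $a=\pm\eps\Theta(V)$. For $h\ge0$, write $U(h)=U(t,x+ah)$, and likewise for the other fields. Let $\av\phi=\int_0^\infty e^{-h}\phi(h)dh$ and
\begin{gather*}
\bar U=\av U,\qquad \Xi(h)=U(h)-\bar U,\qquad W=\na w(\bar U)\Xi,\qquad Z=\na z(\bar U)\Xi,\\
\Phi(h)=\int_0^h\na z(V)(U(h')-V)dh'.
\end{gather*}
Thus $\Xi=Wr_1(\bar U)+Zr_2(\bar U)$ and $\av W=\av Z=0$. We abbreviate $W_0=W(0)$ and $Z_0=Z(0)$. Define
\begin{gather*}
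F_1=w(\bar U),\qquad F_2=\av{\eta(U)+R_2}-\eta(\bar U),\qquad F_3=\av{W\Phi},\\
F_\pm(t,x;V)=F_1+\alpha(V)F_2+\beta(V)F_3,\qquad H=(F_+-F_-)\big|_{V=S_\eps U(t,x)} .
\end{gather*}
Let $s=\lambda_1(U(t,x))$, and let $\cL=a(\pa_t+s\pa_x)$ act with $V$ held fixed. At $V=S_\eps U$ the chain rule gives
\begin{equation}\label{split}
\begin{aligned}
a(\pa_t+s\pa_x)\big(F_\pm(t,x;S_\eps U)\big)&=\cL F_1+\alpha\cL F_2+\beta\cL F_3+\pa_VF_\pm\cdot\cL S_\eps U\\
&=:(A)+(B)+(C)+(D).
\end{aligned}
\end{equation}

We call $\Xi(h)$, $U(h)-V$, $\int_0^h|U-V|$ and the constants $\Xi(0)$, $V-\bar U$ \emph{first-order} quantities. Since $c\le\Theta\le1$, their second and third moments with respect to $(1+h)^ne^{-h}dh$ are $O(\cQ)$ and $O(\cC)$ respectively, for each fixed $n$. We write $\approx$ for equality up to $O(\cC+\fe)$. By H\"older's inequality, the average of a product of three first-order quantities is $\approx0$. In particular, the coefficient of a quadratic term may be evaluated at either $\bar U$ or $V$. Averages of terms containing $R_i$ or $ag_i$ are also $\approx0$.

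\subsection{Estimate of $(A)$}
Put $X(h)=f(U(h))-f(\bar U)-s\,\Xi(h)+R_1(h)$. By \eqref{approx} and the identity $\av{\pa_h\phi}=\av\phi-\phi(0)$,
\begin{equation}\label{LU}
\cL U(h)=-\pa_hX+ag_1,\qquad \cL\bar U=X(0)-\av X+a\av{g_1}.
\end{equation}
Differentiating $Df\,r_1=\lambda_1r_1$ shows that $\na w\,D^2f(r_1,r_1)=\pa_w\lambda_1$ and $\na w\,D^2f(r_1,r_2)=\pa_z\lambda_1$. Therefore
\begin{equation}\label{Y}
Y:=\na w(\bar U)X=(\lambda_1(\bar U)-s)W+\tfrac12\pa_w\lambda_1W^2+\pa_z\lambda_1WZ+\kappa_1Z^2+O(|\Xi|^3+b).
\end{equation}
Also $s-\lambda_1(\bar U)=\pa_w\lambda_1W_0+\pa_z\lambda_1Z_0+O(|\Xi(0)|^2)$. The product $W_0Z_0$ thus cancels in $Y(0)$, and
\begin{equation}\label{A}
(A)\approx Y(0)-\av Y\approx-\tfrac12\pa_w\lambda_1\big(W_0^2+\av{W^2}\big)-\pa_z\lambda_1\av{WZ}+\kappa_1\big(Z_0^2-\av{Z^2}\big).
\end{equation}

\subsection{Estimate of $(B)$}
Let $\Psi(U)=q(U)-s\eta(U)-\na\eta(\bar U)(f(U)-sU)$. The two equations in \eqref{approx} give
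\[
\cL F_2\approx\Psi(U(0))-\av{\Psi(U)}-a\av\mu .
\]
We have $\na\Psi=(\na\eta-\na\eta(\bar U))(Df-s)$. Hence $\bar U$ is a critical point of $\Psi$, with Hessian $D^2\eta\,(Df-s)$. The symmetry of this matrix forces $D^2\eta(r_1,r_2)=0$. Since $s-\lambda_1(\bar U)$ is of first order, $\Psi(U(h))-\Psi(\bar U)$ equals $\kappa_2Z^2$ up to terms of third order. By the choice of $\alpha$,
\begin{equation}\label{B}
(B)\approx-(\kappa_1+\nu)\big(Z_0^2-\av{Z^2}\big)-\alpha a\av\mu .
\end{equation}

\subsection{Estimate of $(C)$}
By \eqref{LU},
\[
\cL\Phi=\na z(V)\Big(X(0)-X(h)+a\int_0^hg_1\Big).
\]
Up to terms of second order and $O(b)$, we have $\na z(V)X=(\lambda_2-\lambda_1)Z$. As $\av W=0$, it follows that $\av{W\cL\Phi}\approx(\lambda_1-\lambda_2)\av{WZ}$. Next,
\[
\cL W=-\pa_hY-\cL F_1+D^2w(\bar U)(\cL\bar U,\Xi)+a\na w(\bar U)g_1,
\]
and $\av{\Phi\,\pa_hY}=\av{Y(\Phi-\pa_h\Phi)}$ because $\Phi(0)=0$. By \eqref{LU}--\eqref{A}, the quantities $Y$, $\cL F_1$ and $D^2w(\cL\bar U,\Xi)$ are of second order, apart from terms containing $b$. Hence $\av{\Phi\,\cL W}\approx0$, and
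\begin{equation}\label{C}
(C)\approx\pa_z\lambda_1\av{WZ}.
\end{equation}

\subsection{Estimate of $(D)$}
Put $\dot V=\cL S_\eps U$. By \eqref{approx} and Taylor's formula,
\[
\eps(\pa_t+s\pa_x)S_\eps U=\tfrac12\big(s-Df(U(t,x))\big)\Delta_\eps U+O(\cQ+\fe).
\]
The first term on the right is annihilated by $\na w(U(t,x))$. Thus
\begin{equation}\label{Vdot}
\dot V=O(\cQ^{1/2}+\fe),\qquad \na w(V)\dot V=O(\cQ+\fe).
\end{equation}

The function $F_\pm$ depends on $V$ through $a$, through $\Phi$, and through $\alpha$ and $\beta$. For the first dependence we use $a\pa_aU(h)=h\pa_hU(h)$, $a\pa_a\Phi=h\pa_h\Phi-\Phi$ and $\av{h\pa_h\phi}=\av{(h-1)\phi}$. They give
\[
a\pa_aF_1=\av{hW},\qquad a\pa_aF_2=O(\cQ+\fe),\qquad a\pa_aF_3=O(\cQ).
\]
With $a$ held fixed, $\pa_VF_3=-\av{hW}\na z(V)+O(\cQ)$. The derivatives of $\alpha$ and $\beta$ multiply $F_2$ and $F_3$, which are $O(\cQ+\fe)$. By \eqref{Theta},
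\[
\pa_VF_\pm=\av{hW}\big(\na\log\Theta-\beta\na z\big)+O(\cQ+\fe)=\av{hW}(\pa_w\log\Theta)\na w(V)+O(\cQ+\fe).
\]
Together with \eqref{Vdot}, this shows that
\begin{equation}\label{D}
(D)\approx0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{riccati}]
Let $P^w_\pm=\av{|w(U(h))-w(U(0))|^2}$, and define $P^z_\pm$ in the same way. Since $\av W=\av Z=0$,
\[
W_0^2+\av{W^2}=\av{(W-W_0)^2}\approx P^w_\pm,\qquad Z_0^2-\av{Z^2}\approx P^z_\pm-2\av{Z^2}.
\]
Moreover $\av{Z^2}\le C\cV$ and $|a\av\mu|\le C\eps S_\eps|\mu|$. Insert \eqref{A}, \eqref{B}, \eqref{C} and \eqref{D} in \eqref{split}, add the results for the two signs of $a$, and divide by $\Theta$. This gives
\begin{equation}\label{ric0}
\eps(\pa_t+\lambda_1\pa_x)H+c\sum_\pm\big(P^w_\pm+\nu P^z_\pm\big)\le C\big(\nu\cV+\cC+\fe+\eps S_\eps|\mu|\big).
\end{equation}
Write $\theta(x)=\Theta(S_\eps U(x))$. Since $F_1=\av{w(U)}+O(\cQ)$,
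\begin{equation}\label{HDelta}
H(x)=(\Delta_{\theta(x)\eps}w)(x)+O(\cQ+\fe).
\end{equation}
Hence $H^2+G[w]\le C(P^w_++P^w_-+\cC+\fe)$, and also $G[z]\le C(P^z_++P^z_-)$. Lemma \ref{kernels}(1) gives $\cQ\le C(G[w]+G[z]+\cV)$. So \eqref{ric} follows from \eqref{ric0} and \eqref{cubic}, the term $C\delta\cQ$ being absorbed when $c_0$ is small.

The bound for $H$ in \eqref{size} follows from \eqref{HDelta}. With $V$ fixed, $a\pa_xU(h)=\pa_h\Xi$. Integration by parts in $h$ then gives $a\pa_xF_1=-W_0$ and $a\pa_xF_2,\ a\pa_xF_3=O(\cQ+\fe)$. As $\eps\pa_xS_\eps U=O(\cQ^{1/2})$ and $\pa_VF_\pm=O(1)$, we obtain \eqref{size}.

By \eqref{cubic}, $\cQ+\fe\le C\mathfrak r$. The first bound in \eqref{compare} therefore follows from \eqref{HDelta} and Lemma \ref{kernels}(2). For the second, fix $x$. The same lemma, with the constant $\theta=\theta(x)$, gives
\[
|\Delta_\eps w|(x)\le C\big((1+S_\eps)|\Delta_{\theta\eps}w|\big)(x).
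\]
At another point $x'$, replacing $\Delta_{\theta(x)\eps}w(x')$ by $\Delta_{\theta(x')\eps}w(x')$ costs at most
\[
C|\theta(x)-\theta(x')|\,\cQ(x')^{1/2}\le C\big(\cQ(x)+\cQ(x')+|U(x')-U(x)|^2\big).
\]
The average of this cost against the kernel of $S_\eps$ is at most $C((1+S_\eps)\cQ)(x)$. Now use \eqref{HDelta} again.
\end{proof}

\subsection{Integration of the Riccati inequality}

Fix $\zeta\in C_c^\infty(\cB)$ with $0\le\zeta\le1$. A hat denotes multiplication by $\zeta$. For $k=2,3$, put
\[
\vv=(\hat w,\hat z,\hat\lambda_1,\hat\lambda_2),\qquad m_k(\eps)=\sup_{|y|\le\eps}\|\vv(\cdot,\cdot+y)-\vv\|_k .
\]
Let $L\ge1$ and $r=L\eps\le1$. The operation $\sharp$ refers to this $r$. We write $O_*(\eps)$ for a function bounded by $C_*\eps/(1+x^2)$. We have
\begin{equation}\label{zeta}
|\zeta(t,x+y)-\zeta(t,x)|\le C_*\frac{|y|+y^2}{1+x^2}.
\end{equation}
For bounded $\phi$ this gives $\zeta^2\cQ[\phi]=\cQ[\hat\phi]+O_*(\eps)$, and the same for $G$ and $\cV$. It also shows that $\zeta$ commutes with $S_\eps$ and $\Delta_\eps$ up to $O_*(\eps)$. Set
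\[
e=\zeta^2\fe+\frac{C_*\eps}{1+x^2},\qquad \cT=(\zeta S_\eps|\mu|)^\sharp,
\]
with $C_*$ so large that $e$ dominates the finitely many terms $O_*(\eps)$ that occur below. From \eqref{size}, \eqref{compare}, \eqref{cubic} and Lemma \ref{kernels}(1) we get
\begin{gather}
\hat H^2\le C(\delta^2+e),\qquad \|\hat H\|_k+\eps\|\pa_x\hat H\|_k\le C\big(m_k(\eps)+\|e\|_{k/2}^{1/2}\big),\label{size2}\\
\|\hat H\|_k\le C\big(\|\Delta_\eps\hat w\|_k+\mathfrak r_k\big),\qquad \|\Delta_\eps\hat w\|_k\le C\big(\|\hat H\|_k+\mathfrak r_k\big),\label{compare2}
\end{gather}
where $\mathfrak r_k=\delta^{1/2}m_k(\eps)+\|e\|_{k/2}^{1/2}$.

Let $\mathcal P_r$ be the set of probability measures $\pi$ on $\R$ with $\int y^2d\pi\le r^2$. Define
\[
H^+(t,x)=\max_{\pi\in\mathcal P_r}\int\hat H(t,x+y)d\pi(y),\qquad H^-(t,x)=\min_{\pi\in\mathcal P_r}\int\hat H(t,x+y)d\pi(y),
\]
and $M=|H^+|+|H^-|$. The functions $H^\pm$ are Lipschitz, vanish for $t$ near $\pa J$, and are $O(x^{-2})$ at infinity. For $\phi\ge0$ and $\pi\in\mathcal P_r$ we have $\int\phi(x+y)d\pi\le2\phi^\sharp(x)$. Since $H^-\le\hat H\le H^+$, it follows that
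\begin{equation}\label{M}
\hat H^2\le M^2\le C(\hat H^2)^\sharp\le C(\delta^2+e^\sharp).
\end{equation}

Let $(t,x)$ be a point of differentiability of $H^\pm$, and let $\pi$ be an optimal measure there. By Lemma \ref{ball},
\begin{equation}\label{envelope}
\na_{t,x}H^\pm=\int\na_{t,x}\hat H\,d\pi,\qquad \eps\|\pa_x\hat H\|_{L^2(\pi)}\le\frac{2M}{L}.
\end{equation}
Here and below, integrands are evaluated at $(t,x+y)$. Multiply \eqref{ric} at $(t,x+y)$ by $\zeta(t,x)\zeta(t,x+y)$ and integrate against $\pi$. All terms are bounded, except those containing $\pa_tH$ or $\mu$. In the bounded terms, \eqref{zeta} allows us to move $\zeta$ at a cost $O_*(\eps)$. We obtain
\begin{equation}\label{int1}
\eps\zeta\pa_tH^\pm+\int\Big(\eps\hat\lambda_1\pa_x\hat H+c\big(\hat H^2+G[\hat w]+\nu\cQ[\vv]\big)\Big)d\pi\le C\big(\nu\cV[\vv]^\sharp+e^\sharp+\eps\cT\big).
\end{equation}

We now replace the rough speed $\hat\lambda_1(t,x+y)$ by $\bar\lambda(t,x)$, where $\bar\lambda=S_r\hat\lambda_1$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator in $x$, and put
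\[
\psi=S_\eps\hat\lambda_1-\bar\lambda,\qquad \Gamma=\big((\psi^2)^\sharp\big)^{1/2}+r\mathcal M(\pa_x\bar\lambda).
\]
Since $|\hat\lambda_1-S_\eps\hat\lambda_1|\le C\cQ[\vv]^{1/2}$,
\[
\|\hat\lambda_1-\bar\lambda(t,x)\|_{L^2(\pi)}\le C\Big(\int\cQ[\vv]d\pi\Big)^{1/2}+C\Gamma(t,x).
\]
By \eqref{envelope} and Young's inequality, the first term on the right can be absorbed into the term $c\nu\cQ[\vv]$ of \eqref{int1}. Therefore
\begin{equation}\label{int2}
\eps(\zeta\pa_t+\bar\lambda\pa_x)H^\pm+c(H^\pm)^2+c\int G[\hat w]d\pi\le C(\cR+\eps\cT),
\end{equation}
where
\[
\cR=\nu\cV[\vv]^\sharp+\frac{M^2}{\nu L^2}+\frac{M\Gamma}{L}+e^\sharp .
\]
By Lemma \ref{kernels}(1) and $m_k(r)\le2Lm_k(\eps)$, we have $\|\psi\|_k+r\|\pa_x\bar\lambda\|_k\le Cm_k(r)$ and $\eps\|\pa_x\psi\|_k\le Cm_k(\eps)$. Lemma \ref{kernels}(4) and the maximal theorem then give
\[
\|\Gamma\|_k^2\le CLm_k(r)m_k(\eps),\qquad \|\cV[\vv]^\sharp\|_{k/2}\le CLm_k(\eps)^2 .
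\]
Consequently
\begin{equation}\label{R}
\|\cR\|_{k/2}\le C\Big(\nu Lm_k(\eps)^2+\frac{\|M\|_k^2}{\nu L^2}+\|M\|_k\Big(\frac{m_k(L\eps)m_k(\eps)}{L}\Big)^{1/2}+\|e^\sharp\|_{k/2}\Big).
\end{equation}

We use \eqref{int2} in two ways. In both we integrate by parts, using $\eps|\pa_t\zeta|\le e^\sharp$ and $\eps|\pa_x\bar\lambda|\le\Gamma/L$.

First let $L=1$. Then $\pi([-2\eps,2\eps])\ge3/4$, so that
\[
\int G[\hat w]d\pi\ge cG_0[\hat w](x),\qquad G_0[\phi](x):=\iint_{[-2,2]^2}|\phi(x+\eps h)-\phi(x+\eps h')|^2dhdh'.
\]
Integrating \eqref{int2} gives
\begin{equation}\label{L2}
\|G_0[\hat w]\|_1\le C\|\cR\|_1+C\eps\|\cT\|_1\qquad(L=1).
\end{equation}

For general $L$, drop the term with $G[\hat w]$ and multiply \eqref{int2} by $\min\{\delta,(\pm H^\pm)_+\}$. As a function of $H^\pm$, this factor has a primitive bounded by $M^2$. With $P=\max\{(H^+)_+,(-H^-)_+\}$ we find
\[
\iint P^2\min\{\delta,P\}\le C\iint M\cR+C\delta\eps\|\cT\|_1 .
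\]
Now $P\le M\le2P$, and \eqref{M} gives $P^3\le CP^2\min\{\delta,P\}+C(e^\sharp)^{3/2}$. Hence
\begin{equation}\label{L3}
\|M\|_3^3\le C\|\cR\|_{3/2}^{3/2}+C\delta\eps\|\cT\|_1 .
\end{equation}

\subsection{Estimate of the error terms}\label{sec:error}

From now on $U$ again denotes the weak solution. We write $\overline{\lim}$ for $\limsup_{\ell\to0}\limsup_{\tau\to0}$.

\begin{lemma}\label{errors}
Let $\mathcal A(\eps)=\overline{\lim}\,\big(\|e^\sharp\|_{3/2}^{3/2}+\delta\eps\|\cT\|_1\big)$. Then $\mathcal A(\eps)\le C_*\eps$ for small $\eps$, and
\[
\limsup_{\eps\to0}\frac{\mathcal A(\eps)}{\eps}\le CL\big(\delta^{-3}\cJ(\cB)+\delta|\mu_\eta|(\cB)\big),\qquad
\overline{\lim}\,\big(\|e^\sharp\|_1+\eps\|\cT\|_1\big)\le C_*\eps^{2/3}.
\]
\end{lemma}

\begin{proof}
Since $\eps|\pa_xS_\eps|\mu||\le S_\eps|\mu|$, Lemma \ref{kernels}(4) gives $\|\cT\|_1\le CL\|\zeta\mu\|_1+C_*\eps$. Thus
\[
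\overline{\lim}\,\|\cT\|_1\le CL|\mu_\eta|(\cB)+C_*\eps .
\]
We have $e^\sharp\le C_*/(1+x^2)$, so upper limits may be taken inside integrals. For a.e. $t$, as $\tau\to0$, the smoothed fields converge uniformly in $x$ to those obtained by smoothing in $x$ alone. Fix such a $t$ at which $U(t,\cdot)$ has one-sided limits, and consider the three terms of $\zeta^2\fe$. The contribution of points outside $I$ is $O_*(\eps)$.

On $I$, the remainder $|R_i(x)|$ is at most $C$ times the squared oscillation of $U(t,\cdot)$ on $(x-\ell,x+\ell)$. If $x\to y$ and $\ell\to0$, this oscillation has upper limit at most $|[U](t,y)|$. Hence
\[
\overline{\lim}\,(\zeta^2b)^\sharp(x)\le C\sup_{y\in I}\frac{|[U](t,y)|^2}{1+(x-y)^2/r^2}+O_*(\eps).
\]
Since $R_i\to0$ a.e. in $I$, the average of $b$ contributes only $O_*(\eps)$ in the limit.

For the last term, suppose that a finite set $\Pi\subset I$ and a number $r_0\in(0,\infty]$ have the following property: $|U(t,y)-U(t,y')|\le\delta$ for a.e. $y,y'\in I$ with $|y-y'|<r_0$ that are not separated by a point of $\Pi$. For $\ell\le\eps$, the last term of $\fe$ is then at most
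\[
C\exp\Big(-\frac{\mathrm{dist}(x,\Pi\cup\pa I)}{2\eps}\Big)+C\exp\Big(-\frac{r_0}{2\eps}\Big),\qquad x\in I .
\]
As $\int(1+y^2/r^2)^{-3/2}dy=2r$, we conclude that
\begin{equation}\label{slice}
\overline{\lim}\,\frac1\eps\int_\R(e^\sharp)^{3/2}dx\le CL\Big(\sum_{y\in I}|[U](t,y)|^3+\#\Pi\Big)+C_*\eps^{1/2}+\frac{C_*}{\eps}\exp\Big(-\frac{r_0}{2\eps}\Big).
\end{equation}

By tameness we may take $r_0=\infty$ and $\#\Pi\le N_\delta(t)$. In view of Lemma \ref{jumps}, the left-hand side of \eqref{slice} is then bounded by a fixed integrable function of $t$. In particular $\mathcal A(\eps)\le C_*\eps$.

We may also take for $\Pi$ the set of jumps larger than $\delta/2$. A suitable $r_0=r_0(t)>0$ exists by compactness, because $U(t,\cdot)$ has one-sided limits on $\overline I$. Now $\#\Pi\le8\delta^{-3}\sum|[U]|^3$, and the reverse Fatou lemma gives the second assertion.

The third follows from H\"older's inequality, since $e^\sharp\le C_*\eps x^{-2}$ outside a bounded set.
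\end{proof}

The smoothed vector $\vv$ converges in $L^2$ and $L^3$ to the one built from $U$. We can therefore pass to the limit in $m_k$, $\Delta_\eps\hat w$ and $\Delta_\eps\hat z$, and we keep the same names for the limits. Since $\lambda_1,\lambda_2$ are Lipschitz functions of $(w,z)$,
\begin{equation}\label{mk}
m_k(\eps)\le C\sup_{|y|\le\eps}\|(\hat w,\hat z)(\cdot,\cdot+y)-(\hat w,\hat z)\|_k+C_*\eps .
\end{equation}

\subsection{Conclusion}

\emph{Step 1: a small power of $\eps$.} Let $\mathsf F$ be the unitary Fourier transform in $x$, and put
\[
\cN(\eps)=\iint\frac{\eps^2\xi^2}{1+\eps^2\xi^2}\big(|\mathsf F\hat w|^2+|\mathsf F\hat z|^2\big)d\xi dt .
\]
The quadratic form $\int G_0[\phi]dx$ has the multiplier $32\big(1-\sin^2(2\eps\xi)/(2\eps\xi)^2\big)$. By Plancherel's theorem and \eqref{mk},
\begin{gather*}
\cN\le C\|G_0[\hat w]+G_0[\hat z]\|_1,\qquad c\,\cN\le m_2^2\le C\cN+C_*\eps^2,\\
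\|\Delta_\eps\hat w\|_2^2+\|\Delta_\eps\hat z\|_2^2=2\eps\cN'(\eps).
\end{gather*}
Take $L=1$ and work first with the smoothed fields. Let $\mathcal A_2=\|e^\sharp\|_1+\eps\|\cT\|_1+C_*\eps$, and let $\sum$ denote the sum over the two families. By \eqref{L2} and \eqref{R},
\[
m_2^2\le C\Big(\nu m_2^2+\nu^{-1}\sum\|M\|_2^2+\mathcal A_2\Big).
\]
Fix $\nu$ so small that the first term is absorbed. By \eqref{M}, Lemma \ref{kernels}(4) and \eqref{size2}, we have $\|M\|_2^2\le C\|\hat H\|_2(m_2+\mathcal A_2^{1/2})$. Young's inequality and \eqref{compare2} give
\[
m_2^2\le C\sum\|\hat H\|_2^2+C\mathcal A_2\le C\big(\eps\cN'+\delta m_2^2+\mathcal A_2\big).
\]
Fix $\delta$ small and remove the smoothing. By Lemma \ref{errors}, for small $\eps$,
\[
\cN(\eps)\le C_1\eps\cN'(\eps)+C_*\eps^{2/3}.
\]
We may assume $C_1\ge3$, because $\cN'\ge0$. Then $(\eps^{-1/C_1}\cN)'$ is bounded below by a function that is integrable at $0$, so $\cN(\eps)\le C_*\eps^{1/C_1}$. Since $m_3^3\le Cm_2^2$,
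\begin{equation}\label{seed}
m_3(\eps)\le C_*\eps^{s_0},\qquad s_0=\frac1{3C_1}.
\end{equation}
The exponent $s_0$ depends only on the system, on $\eta$ and on $K$.

\medskip
\emph{Step 2: the exponent $1/3$.} We choose the parameters afresh: $L$ is large, $\nu=L^{-3/2}$ and $\delta\le c_0\nu$. Insert \eqref{R} in \eqref{L3} and absorb the terms containing $\|M\|_3$. Then use \eqref{M} and \eqref{compare2}, and remove the smoothing. For small $\eps$ this yields
\begin{equation}\label{rec}
\|\Delta_\eps\hat w\|_3+\|\Delta_\eps\hat z\|_3\le C\Big(L^{-1/4}m_3(\eps)+\Big(\frac{m_3(L\eps)m_3(\eps)}{L}\Big)^{1/2}+\mathcal A(\eps)^{1/3}\Big).
\end{equation}
By Lemma \ref{kernels}(3) and \eqref{mk},
\begin{equation}\label{LP}
m_3(\eps)\le C\sum_{j\ge0}\big(\|\Delta_{2^{-j}\eps}\hat w\|_3+\|\Delta_{2^{-j}\eps}\hat z\|_3\big)+C_*\eps .
\end{equation}

For $\vartheta>0$, let $\phi_\vartheta(\eps)=\eps^{1/3}+\vartheta\eps^{s_0}$ and $\Lambda_\vartheta=\sup_{\eps>0}m_3(\eps)/\phi_\vartheta(\eps)$. This number is finite by \eqref{seed}. Uniformly in $\vartheta$, we have $\phi_\vartheta(L\eps)\le L^{1/3}\phi_\vartheta(\eps)$ and $\sum_j\phi_\vartheta(2^{-j}\eps)\le C\phi_\vartheta(\eps)$. Hence \eqref{rec}, \eqref{LP} and the boundedness of $m_3$ give
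\[
\Lambda_\vartheta\le CL^{-1/4}\Lambda_\vartheta+C_* .
\]
For $L$ large we may absorb the first term and let $\vartheta\to0$. Thus $m_3(\eps)\le C_*\eps^{1/3}$. Since $\cB$ and $\zeta$ are arbitrary, this proves \eqref{besov}.

Now $\Lambda_0=\limsup_{\eps\to0}\eps^{-1/3}m_3(\eps)$ is finite. The same two inequalities give
\[
\Lambda_0\le CL^{-1/4}\Lambda_0+C\limsup_{\eps\to0}(\mathcal A(\eps)/\eps)^{1/3}.
\]
We fix $L$, depending only on the system, on $\eta$ and on $K$. Lemma \ref{errors} then shows that
\begin{equation}\label{asym}
\Lambda_0^3\le C\big(\delta^{-3}\cJ(\cB)+\delta|\mu_\eta|(\cB)\big).
\end{equation}
The constant is independent of $\delta$, $\zeta$ and $\cB$.

\medskip
\emph{Step 3: concentration on the jumps.} We use the commutator argument of \cite{CET94}. Let $U^\ell$ be the mollification of $U$ in $x$, and let $R^\ell=f(U)^\ell-f(U^\ell)$. For any entropy pair,
\[
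\pa_t\tilde\eta(U^\ell)+\pa_x\big(\tilde q(U^\ell)+\na\tilde\eta(U^\ell)R^\ell\big)-\na\tilde\eta(U^\ell)g^\ell=D^2\tilde\eta(U^\ell)(\pa_xU^\ell,R^\ell).
\]
On compact subsets of the interior of $\{\zeta=1\}$, for small $\ell$, we have $\|\pa_xU^\ell\|_3\le Cm_3(\ell)/\ell$ and $\|R^\ell\|_{3/2}\le Cm_3(\ell)^2$. On that interior, $\mu_{\tilde\eta}$ is therefore a measure of total variation at most $C\Lambda_0^3\max_K|D^2\tilde\eta|$. Let $\{\zeta=1\}$ exhaust $\cB$. By \eqref{asym},
\[
|\mu_{\tilde\eta}|(\cB)\le C\max_K|D^2\tilde\eta|\,\big(\delta^{-3}\cJ(\cB)+\delta|\mu_\eta|(\cB)\big).
\]
Take first $\tilde\eta=\eta$ and $\delta$ small. This gives $|\mu_\eta|(\cB)\le C\cJ(\cB)$. It follows that $|\mu_{\tilde\eta}|(\cB)\le C\max_K|D^2\tilde\eta|\,\cJ(\cB)$ for every entropy.

The same bound holds on every open subrectangle of $\cB$, and hence on every Borel subset. So $\mu_{\tilde\eta}$ is carried by the graphs of Lemma \ref{jumps}, and that lemma gives \eqref{formula}. \qed

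\section{Proof of Theorem \ref{continuous}}\label{sec:continuous}

\subsection{Lipschitz bounds}
We use discontinuous entropies, as in \cite{PT00,AMT25}. Work in a small square of the $(w,z)$-plane centered at $(w_0,z_0)$. Entropy pairs are the solutions of $\pa_w\tilde q=\lambda_1\pa_w\tilde\eta$, $\pa_z\tilde q=\lambda_2\pa_z\tilde\eta$. For $k$ near $w_0$, let $\eta_k$ solve the linear Goursat problem
\[
\pa_z(\lambda_1\pa_w\eta_k)=\pa_w(\lambda_2\pa_z\eta_k),\qquad \eta_k=1/\Theta\ \text{ on }\{w=k\}\cup\{z=z_0\}.
\]
The solution is smooth in $(k,w,z)$, and it is positive if the square is small. By \eqref{Theta}, its flux can be normalized so that $q_k=\lambda_1\eta_k$ on $\{w=k\}$. Since $\pa_w(\lambda_1\eta_k-q_k)=\eta_k\pa_w\lambda_1$,
\begin{equation}\label{drift}
\frac{\lambda_1\eta_k-q_k}{w-k}\ge c>0\qquad(w\ne k).
\end{equation}
For smooth $\varphi$, the pairs $\int_{k<w}\varphi(k)(\eta_k,q_k)dk$ and $\int_{k>w}\varphi(k)(\eta_k,q_k)dk$ are again smooth entropy pairs.

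Let $(t_1,t_2)\times I$ be a rectangle on which $U$ takes values in a closed ball contained in this square. Theorem \ref{general} shows that all these entropies are conserved there, as $U$ has no jumps. Letting $\varphi$ concentrate at $k$ from one side, we find that the three fields
\[
(\eta_k,q_k)(U),\qquad \mathbf 1_{\{w>k\}}(\eta_k,q_k)(U),\qquad \mathbf 1_{\{w<k\}}(\eta_k,q_k)(U)
\]
are divergence free in $(t,x)$. Let $X_k\in C^1$ satisfy $\pa_xX_k=\eta_k(U)$ and $\pa_tX_k=-q_k(U)$. Its level curves are graphs over $t$ of bounded slope, and the curve through a given point depends continuously on $k$. We take $t_2-t_1$ so small that the curves meeting the middle third $I'$ of $I$ stay well inside $I$.

In the coordinates $(t,X_k)$, the functions $\mathbf 1_{\{w>k\}}$ and $\mathbf 1_{\{w<k\}}$ have zero distributional derivative in $t$. Both sets are open, so none of these level curves meets both. Let $P\in(t_1,t_2)\times I'$. If $k<w(P)$, then $w\ge k$ on the level curve of $X_k$ through $P$. If $k>w(P)$, then $w\le k$ on it. Let $k\to w(P)$ from both sides. We see that $w=w(P)$ on the level curve of $X_{w(P)}$ through $P$. This curve has slope $\lambda_1(U)$.

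Now take $x_1<x_2$ in $I'$ with $k_1=w(t,x_1)\ne k_2=w(t,x_2)$, and let $\gamma_1,\gamma_2$ be the corresponding curves. They cannot meet. Hence
\[
\psi(t')=X_{k_1}(t',\gamma_2(t'))-X_{k_1}(t,x_1)
\]
is positive on $(t_1,t_2)$. We have $\psi(t)\le C(x_2-x_1)$, and $\psi'/(k_2-k_1)\ge c$ by \eqref{drift}. Follow $\psi$ forward in time if $k_2<k_1$, and backward otherwise. With the same argument for $z$, we obtain
\begin{equation}\label{lip}
-\frac{C}{t_2-t}\le\pa_xw,\ \pa_xz\le\frac{C}{t-t_1}\qquad\text{ in }(t_1,t_2)\times I'.
\end{equation}
The equation then bounds $\pa_tU$. So $U$ is locally Lipschitz, and $w$ and $z$ are constant along their characteristics.

\subsection{Uniqueness}
Let $U$ and $\tilde U$ be two solutions that agree at a time $t_0\in[0,T)$. By compactness of $\T$ and continuity, it suffices to show that they agree for $t>t_0$ near each point $(t_0,x_0)$. Let $(w_0,z_0)$ be their common value there, and suppose for definiteness that $\lambda_1>\lambda_2$. Apply \eqref{lip} with $t_1=t_0$. For $t>t_0$ near our point, both solutions are locally Lipschitz, and $\pa_xz,\ \pa_x\tilde w\ge-C_*$.

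Put $A_1=|w-\tilde w|$ and $A_2=|z-\tilde z|$. Let $s_1$ be the mean of $\lambda_1(\cdot,z)$ between $w$ and $\tilde w$, and let $s_2$ be the mean of $\lambda_2(\tilde w,\cdot)$ between $z$ and $\tilde z$. The transport equations for the Riemann invariants give
\[
\pa_t(w-\tilde w)+\pa_x\big(s_1(w-\tilde w)\big)=\big(\lambda_1(\tilde w,\tilde z)-\lambda_1(\tilde w,z)\big)\pa_x\tilde w+\pa_xz\int_{\tilde w}^w\pa_z\lambda_1(k,z)dk ,
\]
and a similar identity for $z-\tilde z$. Therefore
\[
\pa_tA_i+\pa_x(s_iA_i)\le C\big(A_1|\pa_xz|+A_2|\pa_x\tilde w|\big),\qquad i=1,2 .
\]
Let $\omega_1=2-\Lambda(z-z_0)$ and $\omega_2=2+\Lambda(\tilde w-w_0)$. By strict hyperbolicity and the one-sided bounds,
\[
(\pa_t+s_1\pa_x)\omega_1\le-c\Lambda|\pa_xz|+C_*\Lambda,\qquad (\pa_t+s_2\pa_x)\omega_2\le-c\Lambda|\pa_x\tilde w|+C_*\Lambda .
\]
Fix $\Lambda$ large, and then shrink the neighborhood so that $1\le\omega_i\le3$. We get
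\[
\pa_t\sum_i\omega_iA_i+\pa_x\sum_is_i\omega_iA_i\le C_*\sum_i\omega_iA_i .
\]
Integrate over a trapezoid whose sides move inward faster than $\max|s_i|$, starting from a time $t'>t_0$. Apply Gronwall's lemma and let $t'\to t_0$. This gives $A_1=A_2=0$. \qed

\section{Proof of Theorem \ref{shocks}}\label{sec:shocks}

Write \eqref{Ec} in the form \eqref{S} with $U=(\vr,\vr u)$, $\cU=\{\vr>0\}$ and $g=0$. Then
\[
\lambda_{1,2}=u\pm\sqrt{p'(\vr)},\qquad w,z=u\pm\int_1^\vr\frac{\sqrt{p'(s)}}{s}ds,\qquad \pa_w\lambda_1=\pa_z\lambda_2=\frac{2p'+\vr p''}{4p'}>0 .
\]
The image of $(w,z)$ is defined by the condition that $w-z$ lie in an interval, so it is convex. The energy $\eta=\cE$ has a positive definite Hessian in $U$. Thus (H1)--(H3) hold, and Theorem \ref{general} gives (i) and (ii).

For (iii), put $v=1/\vr$ and $P(v)=p(1/v)$, so that $P'<0<P''$. The Rankine--Hugoniot conditions read
\[
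[u]=j[v],\qquad j^2=-[P]/[v],\qquad \sigma=u^--jv^- .
\]
For a fixed left state they define two curves through that state, one for each sign of $j$, parametrized by $v^+$. The speed $\sigma$ is strictly monotone along each of them, because $P$ is strictly convex. By formula \eqref{laxformula}, a jump with $\sigma[\cE]-[\cF]\ge0$ therefore has $\sigma[\tilde\eta]-[\tilde q]\ge0$ for every convex entropy. If $\cD\ge0$, then by (ii) this applies to all jumps at a.e. time. Now \eqref{formula} gives $\mu_{\tilde\eta}\ge0$. \qed

\section{Proof of Theorem \ref{vacuum}}\label{sec:vacuum}

By Theorem \ref{continuous}, the solution is locally Lipschitz in $\{\vr>0\}$, and so $\cD=0$ there. It remains to cross the vacuum set. Fix $\Lambda>\sup(|u|+\sqrt{p'(\vr)})$. Let
\[
\Diamond=\{|x-x_*|+\Lambda|t-t_*|<r_*\}\Subset Q_T,\qquad O=\Diamond\cap\{\vr>0\}.
\]

\subsection{Vacuum does not form}
The next lemma adapts the lower bound on the density that G. Chen \cite{Che17} proved for classical solutions.

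\begin{lemma}\label{novac}
If $\{t_0\}\times[x_1,x_2]\subset O$, then $O$ contains every $(t,x)$ with $x_1+\Lambda|t-t_0|\le x\le x_2-\Lambda|t-t_0|$.
\end{lemma}

\begin{proof}
These points lie in $\Diamond$. By time reversal it suffices to treat the triangle where $t\ge t_0$. Suppose that $\vr$ first vanishes in this triangle at a time $t_1$, and consider only times $t<t_1$.

Let $y\in C^1(\Diamond)$ be the mass coordinate, with $\pa_xy=\vr$ and $\pa_ty=-\vr u$. Along the characteristics of $w$ and of $z$ it changes at the rates $\vr\sqrt{p'(\vr)}$ and $-\vr\sqrt{p'(\vr)}$. By \eqref{pressure}, $\vr\sqrt{p'(\vr)}$ is an increasing function of $w-z$. For two points $x\le x'$ of a time slice, let $\Delta$ denote the value at $x'$ minus the value at $x$. Choose $A>0$ such that $\Delta w,\Delta z\le A\Delta y$ at time $t_0$. We claim that, for every $\vartheta>0$,
\begin{equation}\label{barrier}
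\max\{\Delta w,\Delta z\}-A\Delta y<\vartheta(1+t-t_0).
\end{equation}
Otherwise there is a first time at which equality holds for some $x<x'$.

If the maximum is $\Delta w$, then $\Delta(w-z)\ge0$. Along the two characteristics of $w$, the difference $\Delta w$ is constant, and $\Delta y$ has a nonnegative derivative at that time. These characteristics stay in the triangle when followed backward. Thus \eqref{barrier} already fails slightly earlier, which is a contradiction. If the maximum is $\Delta z$, then $\Delta(w-z)\le0$, and the characteristics of $z$ give the same contradiction.

Letting $\vartheta\to0$ gives $\pa_xu\le A\vr$, and so $(\pa_t+u\pa_x)\vr^{-1}\le A$. Backward particle paths stay in the triangle. Hence $\vr^{-1}$ is bounded there for $t<t_1$, contrary to the choice of $t_1$.
\end{proof}

\subsection{Conclusion}
For $(t,x)\in\R^2$, let $d(t,x)$ be the distance from $x$ to $\{x':(t,x')\notin O\}$. It vanishes exactly outside $O$. It is $1$-Lipschitz in $x$, and by Lemma \ref{novac} it is $\Lambda$-Lipschitz in $t$. So if $(t,x)\notin O$, then for every $t'$ there is a point $(t',x')\notin O$ with $|x'-x|\le\Lambda|t'-t|$. By polygonal approximation and the Arzel\`a--Ascoli theorem, each point outside $O$ lies on a Lipschitz graph over the whole time axis that avoids $O$. It follows that every time slice of a connected component $O_j$ of $O$ is an interval.

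Let $\varphi\in C_c^\infty(\Diamond)$, and let $\chi$ be smooth with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The function $\varphi\,\chi(d/\vartheta)\mathbf 1_{O_j}$ is Lipschitz and has compact support in $O_j$, where $\cD=0$. Hence
\[
\Big|\iint_{O_j}\chi(d/\vartheta)\big(\cE\pa_t\varphi+\cF\pa_x\varphi\big)\Big|\le\frac{C_*}{\vartheta}\iint_{O_j\cap\{d\le2\vartheta\}}|\varphi|\big(|\cE|+|\cF|\big).
\]
Each time slice of $O_j\cap\{d\le2\vartheta\}$ has length at most $4\vartheta$. For small $\vartheta$, its points in the support of $\varphi$ lie within distance $2\vartheta$ of the vacuum set. The functions $\cE$ and $\cF$ are continuous and vanish on that set. Thus the right-hand side tends to $0$ with $\vartheta$. Summing the resulting identities over $j$ gives $\langle\cD,\varphi\rangle=0$, because $\cE=\cF=0$ on $\Diamond\setminus O$. Therefore $\cD=0$ in $Q_T$.

The conservation of the total energy follows by integration in $x$. On an interval there is no boundary flux, since $|\cF|\le C_*|\vr u|^{1/2}$. \qed

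\appendix
\section{Appendix}\label{appendix}

\begin{lemma}\label{kernels}
Let $\phi(t,x)$ be bounded, let $k\in\{2,3\}$, and put $m=\sup_{|y|\le\eps}\|\phi(\cdot,\cdot+y)-\phi\|_k$.
\begin{itemize}
\item[(1)] We have $\cV[\phi]\le C\cQ[\phi]$, $\ \cQ[\phi]\le C(G[\phi]+\cV[\phi])$ and $\eps|\pa_x\cV[\phi]|\le\cV[\phi]$. Moreover
\[
|\phi-S_\eps\phi|+|\Delta_\eps\phi|\le C\cQ[\phi]^{1/2},\qquad \|\cQ[\phi]\|_{k/2}\le Cm^2 .
\]
\item[(2)] For $\theta>0$, $\ \Delta_{\theta\eps}=\big(\theta^{-1}+(\theta-\theta^{-1})S_{\theta\eps}\big)\Delta_\eps$.
\item[(3)] If $\phi\in L^k$, then $m\le C\sum_{j\ge0}\|\Delta_{2^{-j}\eps}\phi\|_k$.
\item[(4)] If $\phi\ge0$ is Lipschitz in $x$, then $\|\phi^\sharp\|_n\le C\|\phi+r|\pa_x\phi|\|_n$ for every $n\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The first two bounds follow from the triangle inequality, and the third from differentiating the kernel. The last two follow from the inequalities of Cauchy--Schwarz and Minkowski, with $\|\phi(\cdot,\cdot+\eps h)-\phi\|_k\le(1+|h|)m$.

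(2) The symbols of $S_\eps$ and $\Delta_\eps$ are $(1+\eps^2\xi^2)^{-1}$ and $2i\eps\xi(1+\eps^2\xi^2)^{-1}$.

(3) The symbols also give $S_{2\eps}-S_\eps=\frac38\Delta_{2\eps}\Delta_\eps$. Sum this over dyadic scales and use $m\le2\|\phi-S_\eps\phi\|_k+\frac12\|\Delta_\eps\phi\|_k$.

(4) Let $\kappa(y)=(1+y^2/r^2)^{-1}$, so that $|\kappa'|\le\kappa/r$. Then
\[
\phi^\sharp(x)\le\int\big|\pa_y\big(\kappa(y)\phi(x+y)\big)\big|dy\le\frac1r\int\kappa(y)\,(\phi+r|\pa_x\phi|)(x+y)dy .
\]
Apply Young's convolution inequality.
\end{proof}

\begin{lemma}\label{ball}
Let $\phi\in C_c^1(\R^2)$ and $\phi^+(t,x)=\sup_{\pi\in\mathcal P_r}\int\phi(t,x+y)d\pi(y)$. The supremum is attained and $\phi^+$ is Lipschitz. If $\pi$ is a maximizer at $(t,x)$, then
\[
\|\pa_x\phi(t,x+\cdot)\|_{L^2(\pi)}\le\frac2r\big(\phi^+-\phi\big)(t,x).
\]
If $\phi^+$ is also differentiable at $(t,x)$, then $\na\phi^+(t,x)=\int\na\phi(t,x+y)d\pi(y)$.
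\end{lemma}

\begin{proof}
The set $\mathcal P_r$ is weakly compact, and $\phi^+$ is a supremum of uniformly Lipschitz functions. The $C^1$ function $\int\phi(\cdot,\cdot+y)d\pi$ touches $\phi^+$ from below at $(t,x)$, which gives the last statement.

Let $n=\|\pa_x\phi(t,x+\cdot)\|_{L^2(\pi)}$. For $s>0$, let $\pi_s$ be the image of $\pi$ under $y\mapsto y+s\,\pa_x\phi(t,x+y)$. Its second moment is at most $(r+sn)^2$. With $\vartheta=r^2/(r+sn)^2$, the measure $\vartheta\pi_s+(1-\vartheta)\delta_0$ thus belongs to $\mathcal P_r$. By maximality,
\[
\vartheta\big(\phi^++sn^2+o(s)\big)+(1-\vartheta)\phi\le\phi^+\quad\text{ at }(t,x).
\]
The terms of order $s$ give $n^2\le2n(\phi^+-\phi)/r$.
\end{proof}

The last lemma is due to Lax \cite{Lax71}; see also \cite[Chapter 8]{Daf16}.

\begin{lemma}\label{lax}
Let $(U(s),\sigma(s))$ be a smooth curve with $U(0)=U^-$ and $f(U(s))-f(U^-)=\sigma(s)(U(s)-U^-)$. For any entropy pair, the jump from $U^-$ to $U(s_1)$ satisfies
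\begin{equation}\label{laxformula}
\sigma[\tilde\eta]-[\tilde q]=-\int_0^{s_1}\sigma'(s)\Big(\tilde\eta(U^-)-\tilde\eta(U(s))-\na\tilde\eta(U(s))\big(U^--U(s)\big)\Big)ds .
\end{equation}
Under {\rm(H1)--(H3)} there is $\delta_1>0$ such that every Rankine--Hugoniot jump between states of $K$ with $|[U]|\le\delta_1$ satisfies $|\sigma[\eta]-[q]|\ge c|[U]|^3$.
\end{lemma}

\begin{proof}
Differentiate the left-hand side of \eqref{laxformula} and use $(Df(U)-\sigma)U'=\sigma'(U-U^-)$. Near $U^-$, uniformly for $U^-\in K$, the Rankine--Hugoniot locus consists of two smooth curves with $U'(0)=r_1$ and $U'(0)=r_2$. On them $\sigma'(0)$ equals $\frac12\pa_w\lambda_1$ and $\frac12\pa_z\lambda_2$ respectively \cite[Section 8.2]{Daf16}. The lower bound follows from (H2) and (H3).
\end{proof}

\end{document}
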